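\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\divrg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}

\title{On the localization of elastic, electromagnetic and acoustic
waves by Bernoulli disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

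\begin{document}
\maketitle

\noindent\textbf{Abstract.} We prove Anderson localization near the
edges of spectral gaps for the Lam\'e system of isotropic elasticity,
and for the Maxwell and acoustic operators, in dimension $n\geq3$. The
coefficients are of alloy type, and the single--site law is any
nondegenerate law with compact support, for instance a Bernoulli law.

\section{Introduction}

A periodic medium may forbid the propagation of waves in some range of
frequencies, and disorder is expected to trap the waves whose frequency
is close to that range. This prediction goes back to Anderson \cite{An}
and John \cite{Jo}. The mathematical question is best seen on an
example. Take a periodic elastic body, toss a coin for each cell, and
stiffen a small part of the cell when the outcome is heads. The
vibrations are governed by
\begin{equation}\label{lame}
H_\omega u=-\divrg\big(\mu_\omega(\nabla u+(\nabla u)^T)\big)
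-\nabla(\lambda_\omega\divrg u),
\end{equation}
where
\[
(\mu_\omega,\lambda_\omega)(x)=(\mu_0,\lambda_0)(x)
+\sum_{k\in\Z^n}\omega_k\,(\mu_1,\lambda_1)(x-k)
\]
and the $\omega_k\in\{0,1\}$ are independent. One asks whether, near the
edges of a gap, the spectrum is almost surely pure point with
exponentially decaying eigenfunctions.

When the $\omega_k$ have a bounded density, and under some further
conditions, localization was proved by Figotin and Klein for acoustic
and electromagnetic waves \cite{FK1,FK2}, and by Klein and Koines
\cite{KK} for a class which includes elastic waves. These proofs need a
Wegner estimate, that is, a bound on the probability that a large sample
has an eigenvalue very close to a given energy. It is obtained by
averaging against the density, and a Bernoulli law has no density.

For $-\Delta+V$ this difficulty was overcome by Bourgain and Kenig
\cite{BK}. Their theorem was extended to general laws by Germinet and
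Klein \cite{GK} and to general band edges by Seelmann and T\"aufer
\cite{ST}; for lattice models see \cite{DS,LZ}. The method combines
Sperner's lemma with a lower bound $\exp(-CR^\gamma\log R)$ for an
eigenfunction at distance $R$ from its peak. For Schr\"odinger operators
$\gamma=4/3$, and the method requires $\gamma<(1+\sqrt3)/2$, see
\cite{BK,GK}.

To get lower bounds for \eqref{lame} we use two ideas from the paper of
Alessandrini, Morassi, Rosset and Vessella \cite{AMRV}. The Lam\'e
system can be differentiated into a system with diagonal principal part,
and the local smallness of a solution is then governed by one ratio of
norms taken on larger sets. The diagonal system has first order terms,
however, and it gives only $\gamma=2$. For smooth acoustic and Maxwell
coefficients such terms can be transformed away, but we know of no such
transformation for \eqref{lame}. As far as we know, localization with a
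Bernoulli law has not been proved for any of these three operators in
dimension greater than one.

Here we prove a Wegner estimate for which $\gamma=2$ is enough, Theorem
\ref{th:wegner}. We deduce spectral and dynamical localization for the
three operators, Theorem \ref{th:main}. The law of the $\omega_k$ is
only required to be bounded and nondegenerate, and the single--site
perturbation may have arbitrarily small support.

Sperner's lemma is replaced by the following argument. A resonant mode
is concentrated in a few small cubes, and it is very close to a space of
low dimension. We reveal the random variables in successive shells
around these cubes. Since the dimension is low, the places where the
mode can peak in a shell form a short list, known before the outer
shells are revealed. At a peak the relevant ratio of norms is under
control. Hence a suitable site near the peak acts on the resonance more
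strongly than all the distant sites together, and almost every shell
offers a new chance of destroying it. The free sites used below are a
variant of those in \cite{BK}. The idea of removing resonances one at a
time, by means of more and more distant sites, appears in Imbrie's work
\cite{Im} on lattice potentials with a large number of values.

We do not treat discontinuous or anisotropic coefficients. The case
$n=2$ is also left open; the restriction $n\geq3$ enters only at the
initial scale.

Section \ref{sec:not} describes the model. Section \ref{sec:res} begins
with the reduction to a diagonal system, Proposition \ref{pr:red}, and
the propagation of smallness, Theorem \ref{th:ps}, from which we obtain
the initial estimate, Proposition \ref{pr:init}. After two deterministic
lemmas we prove the Wegner estimate. We insert it in a multiscale
induction of the type introduced in \cite{FS,DK}, Theorem \ref{th:msa},
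and conclude with Theorem \ref{th:main}.

\section{Notation}\label{sec:not}

Let $n\geq3$. For points of $\R^n$, $|x|$ is the maximum norm and
$|x|_2$ the Euclidean norm. Distances refer to the former, and
$Q_r(y)=\{|x-y|<r\}$. Points of $\Z^n$ are called sites. Functions are
real valued, and $\|u\|_\Omega$ is the norm of $L^2(\Omega)$.

We consider a first order operator $D$ and a coefficient $A(x)$ of one
of the following types.
\begin{itemize}
\item[(E)] Elastic waves: $Du=\frac12(\nabla u+(\nabla u)^T)$ and
$A\xi=2\mu\xi+\lambda(\operatorname{tr}\xi)I_n$ on symmetric matrices
$\xi$, with $\mu,\lambda\in C^{1,1}$.
\item[(M)] Electromagnetic waves: $n=3$, $Du=\curl u$ and $A\xi=a\xi$,
with scalar $a\in C^{0,1}$. Here $u$ is the magnetic field and $1/a$ the
permittivity.
\item[(A)] Acoustic waves: $u$ is scalar, $Du=\nabla u$ and $A\xi=a\xi$,
with scalar $a\in C^{0,1}$.
\end{itemize}
Let $A_0$ and $W$ be coefficients of the chosen type. We assume that
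$A_0$ is $\Z^n$--periodic and positive definite. We assume that $W$ is
compactly supported, positive semidefinite, and positive definite on a
ball $\{|x|_2\leq r_*\}$, $0<r_*\leq1$. For a configuration
$\omega\in[0,1]^{\Z^n}$ we set
\[
A_\omega=A_0+\sum_k\omega_kW(\cdot-k),\qquad H_\omega=D^*A_\omega D .
\]
The operator is defined by its quadratic form on
$\{u\in L^2:Du\in L^2\}$. The $\omega_k$ are independent, with a common
law whose support lies in $[0,1]$ and contains $0$ and $1$. Every
nondegenerate law with compact support takes this form after an affine
change, which can be absorbed in $A_0$ and $W$.

Our spectral assumption is that there are $0<E_-<E_+$ such that
\begin{equation}\label{gap}
(E_-,E_+)\cap\spec H_\omega=\emptyset
\quad\text{for all constant configurations }\omega\equiv s\in[0,1].
\end{equation}
It holds if $D^*A_0D$ has a gap in $(0,\infty)$ and $W$ is not too
large. All energies below lie in $[E_-/2,2E_+]$. The constants $C,c>0$
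depend on $n$, $A_0$, $W$, $E_\pm$ and the law.

We write
\[
\en{u}_\Omega^2=\|u\|_\Omega^2+\|Du\|_\Omega^2,\qquad
[u]_y=\|u\|_{Q_{1/2}(y)},\qquad
\Gamma_ku=W(\cdot-k)^{1/2}Du .
\]
A \emph{solution at energy $E$} in a bounded open set $\Omega$ is a weak
solution of $D^*A_\omega Du=Eu$ with $\en u_\Omega<\infty$. Testing with
$\chi^2u$, where $\chi$ is a cutoff function, gives the Caccioppoli
inequality
\begin{equation}\label{cacc}
\en u_{\Omega'}\leq C\|u\|_\Omega
\qquad\text{if }\Omega'\subset\Omega,\quad
\dist(\Omega',\partial\Omega)\geq1 .
\end{equation}

At an integer scale $L$ we work on the torus $\T=\R^n/(20L\Z)^n$, with
independent variables $\omega_k$ at its sites. Until Theorem
\ref{th:main}, $H_\omega$ denotes the operator on $\T$. Its kernel is
$\ker D$, and Fourier series show that $\|\nabla u\|\leq2\|Du\|$ on
$(\ker D)^\perp$. Hence the positive spectrum consists of eigenvalues
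$e_1(\omega)\leq e_2(\omega)\leq\dots$, which are continuous and
nondecreasing in each $\omega_k$. At most $CL^n$ of them lie in
$(0,2E_+]$. On the span of the corresponding eigenfunctions we have the
frequency bound
\begin{equation}\label{freq}
\|\nabla u\|\leq C\|u\| .
\end{equation}

Let $\Pi$ be an orthogonal projection of finite rank and let
$0\leq t\leq1$. The positive spectrum of $H_\omega+t\Pi$ is again
discrete. If $\dist(E,\spec(H_\omega+t\Pi))\geq\tau$, with
$0<\tau\leq1$, the spectral theorem gives
\begin{equation}\label{res}
\en{(H_\omega+t\Pi-E)^{-1}(g+D^*g')}_\T\leq C\tau^{-1}(\|g\|+\|g'\|).
\end{equation}
Suppose moreover that $t=0$, that $\chi$ is Lipschitz, and that $u$ is a
solution at energy $E$ near $\supp\chi$. Commuting $D$ with $\chi$ in
the weak formulation, we obtain from \eqref{res}
\begin{equation}\label{cut}
\en{\chi u}_\T\leq C\tau^{-1}\|\nabla\chi\|_\infty\,
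\en u_{\supp\nabla\chi}.
\end{equation}

\begin{definition}\label{def}
Let $\ell$ be a large integer, $m>0$ and $\delta_\ell=e^{-\sqrt\ell}$. A
site $y$ is \emph{$(\ell,m,E)$--regular} if every solution at energy $E$
in $Q_{\ell+1}(y)$ satisfies
\[
[u]_y\leq e^{-m\ell}\max\{[u]_z:\ z\in\Z^n,\ |z-y|\leq\ell\}.
\]
It is \emph{$(\ell,m,E)$--good} if there is a site $k$, with
$|k-y|\leq\ell$ and $\omega_k\leq\frac13$, which has the following
property. Whatever value in $[0,1]$ is substituted for $\omega_k$, all
sites $z$ with $|z-y|\leq3\ell$ are $(\ell,m,E')$--regular for all $E'$
with $|E'-E|\leq\delta_\ell$. We call $k$ a \emph{free site} of $y$.
\end{definition}

Regularity of $y$ depends only on the variables within distance $2\ell$
of $y$, and goodness on those within distance $5\ell$. So these
properties have the same probability on $\R^n$ and on any torus of side
at least $20\ell$. We use the completed product measure, for which
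projections of Borel sets are measurable.

\section{Results}\label{sec:res}

\begin{prop}[Reduction to a diagonal system]\label{pr:red}
Let $u$ be a solution in $\Omega$. Set $V=(u,\divrg u)$ in case {\rm(E)}
and $V=u$ in cases {\rm(M)} and {\rm(A)}. Then $V\in H^2_{loc}(\Omega)$
and
\begin{equation}\label{diag}
|\Delta V|\leq C(|V|+|\nabla V|).
\end{equation}
\end{prop}

\begin{proof}
In case (E) we follow the first two steps of
\cite[Proposition 3.5]{AMRV}; see also \cite{AM}. By Korn's inequality
and interior regularity, $u\in H^3_{loc}$. With $\theta=\divrg u$, the
system and its divergence read
\begin{gather*}
\mu\Delta u+(\lambda+\mu)\nabla\theta+2(Du)\nabla\mu
+\theta\nabla\lambda+Eu=0,\\
(\lambda+2\mu)\Delta\theta+2\nabla\mu\cdot\Delta u
+2\nabla(\lambda+\mu)\cdot\nabla\theta
+2\nabla^2\mu:\nabla u+(\Delta\lambda+E)\theta=0 .
\end{gather*}
Both $\mu$ and $\lambda+2\mu$ have positive lower bounds. The first
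equation therefore bounds $\Delta u$, and the second then bounds
$\Delta\theta$.

In case (M) we have $\divrg u=0$, because $E\neq0$. So $u\in H^1_{loc}$
and $a\Delta u=\nabla a\times\curl u-Eu$. In case (A),
$a\Delta u=-\nabla a\cdot\nabla u-Eu$.
\end{proof}

\begin{theo}[Propagation of smallness]\label{th:ps}
Let $b=24n$, $R\geq2$, $k\in\Z^n$, and let $u$ be a solution in
$Q_{bR}(k)$. For every $\sigma\geq CR^2$,
\begin{equation}\label{ps1}
\en u_{Q_R(k)}\leq R^{C\sigma}\|\Gamma_ku\|
+e^{-\sigma}\en u_{Q_{bR}(k)}.
\end{equation}
In particular, if $\en u_{Q_{bR}(k)}\leq e^N\en u_{Q_R(k)}$ with
$N\geq0$, then
\begin{equation}\label{ps2}
\|\Gamma_ku\|\geq R^{-C(R^2+N)}\en u_{Q_R(k)}.
\end{equation}
\end{theo}

\begin{proof}
Let $k=0$ and $\varrho=24\sqrt nR$. We use the Carleman estimate of
Escauriaza and Vessella \cite{EV}, in the form given in
\cite[Theorem 2.1]{NRT}. There is a weight $w$ with
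$|x|_2/(e\varrho)\leq w(x)\leq|x|_2/\varrho$ such that
\[
\int\beta\varrho^2w^{1-2\beta}|\nabla v|^2+\beta^3w^{-1-2\beta}|v|^2
\leq C_n\varrho^4\int w^{2-2\beta}|\Delta v|^2
\]
for all $\beta\geq C_n$ and all $v\in H^2$ supported in
$\{0<|x|_2<\varrho\}$.

Take $v=\zeta V$. Here $\zeta=1$ for $r_*/4\leq|x|_2\leq\varrho/2$,
$\zeta=0$ for $|x|_2\leq r_*/8$ and for $|x|_2\geq3\varrho/4$, and
$\|\zeta\|_{C^2}\leq C$. Since $w\leq1$, the terms produced by
\eqref{diag} are absorbed when $\beta\geq CR^2$, and we get
\[
\int w^{2-2\beta}|\zeta V|^2\leq
C\int_{\supp\nabla\zeta}w^{2-2\beta}(|V|^2+|\nabla V|^2).
\]
We have $w\leq1/12$ on $Q_{2R}(0)$. On the outer part of
$\supp\nabla\zeta$ we have $w\geq1/6$, and on the inner part
$w\geq c/R$. The Caccioppoli inequality for \eqref{diag} now gives
\[
\|V\|_{Q_{2R}(0)}\leq(CR)^\beta\|V\|_{\{|x|_2<r_*/2\}}
+C2^{-\beta}\|V\|_{Q_{bR}(0)}.
\]
By \eqref{cacc}, the left side controls $\en u_{Q_R(0)}$. Also
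$|V|\leq C(|u|+|Du|)$. Finally, let $\chi$ be a cutoff supported in
$\{|x|_2<r_*\}$ and equal to $1$ on the ball of half the radius. Testing
the equation with $\chi^2u$ yields
\[
E\|\chi u\|^2\leq C\|\Gamma_0u\|^2+C\|\Gamma_0u\|\,\|\chi u\| .
\]
Hence $\|V\|_{\{|x|_2<r_*/2\}}\leq C\|\Gamma_0u\|$. The choice
$\beta=2\sigma$ gives \eqref{ps1}, and $\sigma=CR^2+N$ gives
\eqref{ps2}.
\end{proof}

We now fix
\[
\alpha=30n+60,\qquad p_0=\alpha(2n+1).
\]
The next proof adapts the argument of \cite{ST} and the monotonicity
argument of \cite{KSS}.

\begin{prop}[Initial scale]\label{pr:init}
Let $L$ be large and $\kappa=L^{-1/100}$. With probability at least
$1-L^{-p_0}$, every site of $\T$ is $(L,2L^{-1/10},E)$--good for every
$E\in[E_--\kappa/2,E_++\kappa/2]$.
\end{prop}

\begin{proof}
Let $R=(\log L)^{2/5}$. Consider the event that every cube $Q_R(x)$
contains two sites with $\omega_k\leq\frac13$ and two sites with
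$\omega_k\geq\frac23$. Since $n\geq3$, it fails with probability at most
$CL^ne^{-cR^n}\leq L^{-p_0}$. Take a configuration in this event, change
any one variable arbitrarily, and call the result $\omega$.

The cubes $Q_R(k)$ with $\omega_k\geq\frac23$ cover $\T$. Let $u$ be a
normalized eigenfunction, for any configuration, with eigenvalue in
$[E_-/2,2E_+]$. We square \eqref{ps1} and sum over these $k$. The cubes
$Q_{bR}(k)$ overlap at most $CR^n$ times, so the last term is absorbed
for $\sigma=CR^2$. Since $R^2\log R=o(\log L)$, we get
\begin{equation}\label{lift}
\sum_k\omega_k\|\Gamma_ku\|^2\geq R^{-CR^2}\geq\kappa .
\end{equation}
The same holds with $1-\omega_k$ in place of $\omega_k$.

For a constant configuration, the spectrum on $\T$ is contained in the
spectrum on $\R^n$. By \eqref{gap} and continuity there is $j\geq0$ such
that $e_j\leq E_-$ and $e_{j+1}\geq E_+$ for all constant
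configurations, where $e_0=0$. The function $s\mapsto e_{j+1}(s\omega)$
is piecewise analytic on $[0,1]$. Its derivative is the left side of
\eqref{lift} for a corresponding normalized eigenfunction
\cite[Chapter VII, \S4]{Ka}. Hence $e_{j+1}(\omega)\geq E_++\kappa$. The
segment from the constant configuration $1$ to $\omega$ gives
$e_j(\omega)\leq E_--\kappa$ in the same way.

So \eqref{cut} holds with $\tau=\kappa/4$ at every energy within
$\delta_L$ of the stated interval. Let $u$ be a solution in $Q_{L+1}(y)$
at such an energy. By \eqref{cut},
$\en u_{Q_r(y)}\leq e^{-1}\en u_{Q_{r+C/\kappa}(y)}$ whenever
$r+C/\kappa\leq L-1$. Iterating, and using \eqref{cacc}, we find
\[
[u]_y\leq CL^{n/2}e^{-c\kappa L}\max_{|z-y|\leq L}[u]_z
\leq e^{-2L^{9/10}}\max_{|z-y|\leq L}[u]_z .
\]
Thus all sites are regular after any single change. Any site within
distance $R$ of $y$ whose variable is at most $\frac13$ is therefore a
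free site of $y$.
\end{proof}

In the next three statements $K$ is a fixed positive integer, on which
the constants may depend. The integer $\ell$ is large in terms of $K$,
and
\[
L=\ell^\alpha,\qquad m\geq\ell^{-1/10}.
\]
A \emph{defect set} is a union $B\subset\T$ of $K$ closed cubes of
radius $20\ell+\frac12$ centered at sites, not necessarily distinct.

\begin{lem}[Decay]\label{le:dec}
Suppose that all sites outside a defect set $B$ are
$(\ell,m,E)$--regular.

{\rm(i)} Let $u$ be a solution at energy $E$ in
$\Omega\subset\T\setminus B$, and let
$\dist(\Omega',\T\setminus\Omega)\geq d\geq10\ell$. Then
$\en u_{\Omega'}\leq e^{-md/4}\|u\|_\Omega$.

{\rm(ii)} If $\dist(E,\spec H_\omega)\geq\delta_L$, then all sites are
$(L,m',E)$--regular, with $m'=m(1-L^{-1/5})$.
\end{lem}

\begin{proof}
(i) Starting from any site within distance $3/2$ of $\Omega'$, we can
apply the regularity inequality
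$\lfloor(d-3)/\ell\rfloor\geq d/(2\ell)$ times without leaving $\Omega$.
By \eqref{cacc},
$\en u_{\Omega'}\leq CL^{n/2}e^{-md/2}\|u\|_\Omega$, and (i) follows.

(ii) Let $u$ be a solution in $Q_{L+1}(y_0)$ with $[u]_{y_0}>0$. Let
$\rho=L^{3/4}$, and let $y$ be a site with $|y-y_0|\leq L-\rho$. The
distances from $y$ to the points of $B$ fill at most $K$ intervals of
length $41\ell$. So $Q_{\rho-1}(y)\setminus B$ contains an annulus
$\{r-d<|x-y|<r+d\}$ with $r\geq d=\rho/(4K+4)$. We apply (i) in this
annulus, and then \eqref{cut} with a cutoff between $Q_r(y)$ and
$Q_{r+1}(y)$. This gives
\begin{equation}\label{long}
[u]_y\leq CL^{n/2}\delta_L^{-1}e^{-m(d-1)/4}\max_{|z-y|\leq\rho}[u]_z
\leq\tfrac12\max_{|z-y|\leq\rho}[u]_z .
\end{equation}

Now start from $y_0$ and move repeatedly to a maximizing site. At sites
outside $B$ use regularity (a short step), and at sites of $B$ use
\eqref{long} (a long step). The value $[u]_y$ increases strictly, so the
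path reaches a site with $L-\rho<|y-y_0|\leq L$. The values of $|y-y_0|$
crossed by long steps lie in $K$ intervals of length $3\rho$. Hence
there are at least $(L-(3K+1)\rho)/\ell\geq(L-L^{4/5})/\ell$ short
steps, and each contributes a factor $e^{-m\ell}$.
\end{proof}

\begin{lem}[Change at a remote free site]\label{le:free}
Suppose that all sites outside a defect set $B$ are $(\ell,m,E)$--good.
Let $k$ be a free site of one of them, with
$\dist(\supp W(\cdot-k),B)\geq d\geq10\ell$. Let $\hat\omega$ differ
from $\omega$ only at $k$.

{\rm(i)} For $\hat\omega$, all sites outside $B$ are
$(\ell,m,E')$--regular if $|E'-E|\leq\delta_\ell$.

{\rm(ii)} Let the range of $\Pi$ consist of functions supported in $B$,
and let $e^{-md/8}\leq\tau\leq\delta_\ell$. If
$\dist(E,\spec(H_\omega+t\Pi))\geq\tau$, then
$\dist(E,\spec(H_{\hat\omega}+t\Pi))\geq2\tau/3$.
\end{lem}

\begin{proof}
The change affects the regularity only of sites within distance $2\ell$
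of $k$, and Definition \ref{def} covers these. This proves (i).

Suppose that $H_{\hat\omega}+t\Pi$ has a normalized eigenfunction $\psi$
with eigenvalue $E'$, where $|E'-E|<2\tau/3$. It is a solution in
$\T\setminus B$, so Lemma \ref{le:dec}(i) gives
$\|\Gamma_k\psi\|\leq C\tau^2$. Moreover
\[
(H_\omega+t\Pi-E)\psi=(E'-E)\psi
-(\hat\omega_k-\omega_k)\Gamma_k^*\Gamma_k\psi .
\]
The resolvent has norm at most $1/\tau$ on $L^2$. Using \eqref{res} for
the last term, we get $1\leq2/3+C\tau$, which is false for large $\ell$.
\end{proof}

\begin{theo}[Wegner estimate]\label{th:wegner}
Let $B$ be a defect set and let $E\in[2E_-/3,3E_+/2]$. The probability
that all sites outside $B$ are $(\ell,m,E)$--good and that
$\dist(E,\spec H_\omega)\leq3\delta_L$ is at most $e^{-\ell}$.
\end{theo}

\begin{proof}
We set
\[
\delta=\delta_L,\qquad\tau=e^{-2\sqrt\ell},\qquad
\Theta=e^{3\sqrt\ell},\qquad\eta=e^{-\ell^{3/4}}.
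\]
Fixed powers of $L$ are negligible compared with $\Theta$, and fixed
powers of $\Theta$ are negligible compared with $1/\eta$.

\medskip\noindent
\emph{Step 1. A perturbation of low rank removes the resonance.}
Divide the unit cubes that form $B$ into equal cubes of a small fixed
side. Let $Z$ be the space of functions that are constant on each small
cube and vanish outside $B$. Let $\Pi$ be the orthogonal projection on
$Z$, and let $\nu=\dim Z\leq C\ell^n$.

Suppose that all sites outside $B$ are good. Let $X$ be the spectral
subspace of $H_\omega$ for $[E-\delta_\ell,E+\delta_\ell]$. It has an
orthonormal basis of at most $CL^n$ eigenfunctions, each of which
satisfies $[\psi]_y\leq e^{-m\ell}$ for $y\notin B$. So
$\|v\|_{\T\setminus B}\leq\|v\|/10$ for $v\in X$. By \eqref{freq} and
the Poincar\'e inequality, we can fix the small side so that also
$\|v-\Pi v\|_B\leq\|v\|/10$ for $v\in X$.

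We claim that one of the values $t_j=j\delta_\ell/(100(\nu+1))$,
$1\leq j\leq\nu+1$, satisfies
\begin{equation}\label{repair}
\dist(E,\spec(H_\omega+t\Pi))\geq\tau .
\end{equation}
Otherwise each $H_\omega+t_j\Pi$ has a normalized eigenfunction $\psi_j$
with eigenvalue within $\tau$ of $E$. Then
$\|(H_\omega-E)\psi_j\|\leq\delta_\ell/50$. So $\psi_j$ lies within
$1/50$ of $X$, and $\|\Pi\psi_j\|\geq1/2$. By symmetry of the operators,
$|t_i-t_j|\,|(\Pi\psi_i,\Pi\psi_j)|\leq2\tau$. The Gram matrix of the
$\nu+1$ vectors $\Pi\psi_j\in Z$ is therefore strictly diagonally
dominant. This is impossible, since $\dim Z=\nu$.

Fix one of these values $t$. Let $\cR$ be the set of configurations
which satisfy \eqref{repair} and the two conditions in the statement. It
suffices to prove that $\PP(\cR)\leq e^{-2\ell}$.

\medskip\noindent
\emph{Step 2. Shells and quadratic forms.}
Let
\[
q=\ell^{2n+6},\qquad J=\ell^{4n+4},\qquad i_*=(J+2)q,\qquad h=4b .
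\]
Start with $r=10\ell i_*$ and the $K$ centers of $B$. As long as two
centers are within $20r$ of each other, discard one of them and multiply
$r$ by $21$. At the end $r\leq\ell^{6n+12}=L^{1/5}$, the remaining
centers are more than $20r$ apart, and $B$ lies within distance $r$ of
them. Let $d(x)$ be the distance from $x$ to the remaining centers. For
$0\leq i\leq i_*$ set
\[
\Omega_i=\{x\in\T:d(x)>r+10\ell i\},\qquad
S_i=\{k:\supp W(\cdot-k)\not\subset\Omega_i\}.
\]
The sets $\Omega_i$ decrease and the sets of sites $S_i$ increase.

Call $\omega$ \emph{admissible} if all sites outside $B$ are
$(\ell,m,E)$--regular and \eqref{repair} holds with $2\tau/3$ in place
of $\tau$. For such $\omega$ let $G_\omega=(H_\omega+t\Pi-E)^{-1}$. It
satisfies \eqref{res} with the constant $\Theta$. For $g,g'\in Z$ define
\begin{gather*}
T_\omega(g,g')=t^{-1}(g,g')-(G_\omega g,g'),\qquad
T_\omega(g)=T_\omega(g,g),\\
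\varphi_i^\omega(g)=\en{G_\omega g}_{\Omega_i},\qquad
F_i^\omega(g)=\varphi_i^\omega(g)^2+\eta^{2i}\delta^{1/2}\|g\|^2 .
\end{gather*}
The function $G_\omega g$ is a solution at energy $E$ outside $B$. So
Lemma \ref{le:dec}(i) gives
\begin{equation}\label{contr}
\varphi^\omega_{i+1}\leq\eta\varphi^\omega_i,\qquad
F^\omega_{i+1}\leq\eta^2F^\omega_i .
\end{equation}
Let $\ind_i(\omega)$ be the number of negative eigenvalues of the form
$T_\omega-F_i^\omega$ on $Z$. It lies between $0$ and $\nu$ and is
nonincreasing in $i$.

Suppose that two admissible configurations $\omega,\omega'$ agree on
$S_{i+1}$. Then $A_{\omega'}-A_\omega$ is supported in $\Omega_{i+1}$.
We use the identity
\begin{equation}\label{resid}
G_{\omega'}-G_\omega=-G_{\omega'}D^*(A_{\omega'}-A_\omega)DG_\omega .
\end{equation}
It bounds $\en{G_{\omega'}g-G_\omega g}_\T$ by
$C\Theta\varphi^\omega_{i+1}(g)$, and $|T_{\omega'}(g)-T_\omega(g)|$ by
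$C\varphi^\omega_{i+1}(g)\varphi^{\omega'}_{i+1}(g)$. With \eqref{contr}
we obtain, for all $g\in Z$,
\begin{equation}\label{comp}
\begin{gathered}
\en{G_{\omega'}g-G_\omega g}_\T\leq\eta^{1/2}\varphi_i^\omega(g),\\
F_i^{\omega'}(g)\leq4F_i^\omega(g),\qquad
|T_{\omega'}(g)-T_\omega(g)|\leq F_i^\omega(g).
\end{gathered}
\end{equation}

\medskip\noindent
\emph{Step 3. Most indices are quiet.}
Let $\omega\in\cR$, and let $\psi$ be a normalized eigenfunction of
$H_\omega$ with eigenvalue $E'$, where $|E'-E|\leq3\delta$. We call
$f=t\Pi\psi$ a \emph{resonant vector} of $\omega$. We have $\|f\|\leq1$
and $\psi-G_\omega f=(E'-E)G_\omega\psi$. Therefore
\[
\en{\psi-G_\omega f}_\T\leq3\delta\Theta,\qquad
|T_\omega(f,g)|=|(\psi-G_\omega f,g)|\leq3\delta\Theta\|g\|
\quad(g\in Z).
\]
By Step 1, $\|\psi\|_{Q_r(y)}\geq1/(2K)$ for one of the remaining
centers $y$. Apply \eqref{ps2} at a site $k$ with $|k-y|=3r$, with
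$R=4r$ and $N\leq C$. Since $\supp W(\cdot-k)\subset\Omega_{i_*}$, we
get $\en\psi_{\Omega_{i_*}}\geq\exp(-CL^{2/5}\log L)$. Hence
\begin{equation}\label{lower}
\delta^{1/10}\leq\varphi_j^\omega(f)\leq C\qquad(0\leq j\leq i_*).
\end{equation}
Since also $\eta^{2i_*}\geq\delta^{1/8}$, it follows that for
$0\leq j\leq i_*$ and $g\in Z$
\begin{equation}\label{null}
F_j^\omega(f)\leq2\varphi_j^\omega(f)^2,\qquad
|T_\omega(f,g)|\leq F_j^\omega(f)^{1/2}F_j^\omega(g)^{1/2}.
\end{equation}

From now on $q\leq i<(J+1)q$. Put
\[
a_i=\log\frac{\varphi^\omega_{i-h}(f)}{\varphi^\omega_i(f)}\geq1 .
\]
Call $i$ \emph{quiet} for $\omega$ if
\begin{equation}\label{q1}
\ind_{i-1}(\omega)=\ind_{i+q}(\omega)
\end{equation}
and, for some resonant vector $f$ of $\omega$,
\begin{equation}\label{q2}
\varphi^\omega_{i+q}(f)\leq e^{-3\ell^3a_i}\varphi^\omega_i(f).
\end{equation}

By monotonicity, \eqref{q1} fails for at most $\nu(q+1)$ indices. To
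count the failures of \eqref{q2}, fix $f$ and one of the $J$ blocks
$j-q\leq i<j$, where $j$ is a multiple of $q$. For $i<j$ let
$s_i=\log(\varphi_i^\omega(f)/\varphi_j^\omega(f))$. By \eqref{contr}
and \eqref{lower}, these numbers decrease with $i$ and lie in $[1,L]$.
If \eqref{q2} fails at an index $i$ of the block, then
$s_i<3\ell^3(s_{i-h}-s_i)$, and so
$\log(s_{i-h}/s_i)\geq1/(6\ell^3)$. The sum of $\log(s_{i-h}/s_i)$ over
the block telescopes and is at most $h\log L$. So each block contains at
most $\ell^4$ failures.

Consequently, for every $\omega\in\cR$, some residue class modulo $q$
contains at most
\begin{equation}\label{few}
J\ell^4/q+2\nu\leq2\ell^{2n+2}
\end{equation}
indices that are not quiet. Each class has $J$ indices in all.

\medskip\noindent
\emph{Step 4. A short list of sites.}
Fix $i$ and the values of the variables in $S_{i+1}$. We claim that
there is a set $\mathcal C$ of at most $C\ell^{2n}$ sites outside
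$S_{i+1}$ with the following property. For every $\omega\in\cR$ with
these values, and every resonant vector $f$ of $\omega$, some
$k\in\mathcal C$ is a free site of a site outside $B$ and satisfies
\begin{equation}\label{site}
\supp W(\cdot-k)\subset\Omega_{i+2}\setminus\Omega_{i+5},\qquad
\|\Gamma_kG_\omega f\|\geq e^{-\ell^3a_i}\varphi_i^\omega(f).
\end{equation}

Choose one configuration $\bar\omega\in\cR$ with the given values; if
there is none, there is nothing to prove. For each site $y$, write the
quadratic form
$g\mapsto\en{G_{\bar\omega}g}^2_{Q_{1/2}(y)\cap\Omega_i}$ as a sum of at
most $\nu$ squares of linear functionals on $Z$. Among all these
functionals select a basis of their span with maximal volume, as in
Auerbach's lemma. By Cramer's rule, each functional is a combination of
the selected ones with coefficients in $[-1,1]$. Let $Y$ be the set of
the at most $\nu$ sites to which the selected functionals belong. Since
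$(20L)^n\nu^3\leq L^{2n}$, we have
\[
\varphi_i^{\bar\omega}(g)\leq L^n\max_{y\in Y}
\en{G_{\bar\omega}g}_{Q_{1/2}(y)\cap\Omega_i}\qquad(g\in Z).
\]
Let $\mathcal C$ consist of the sites outside $S_{i+1}$ within distance
$40\ell$ of $Y$.

Now take $\omega$ and $f$ as in the claim. By \eqref{comp}, there is
$y\in Y$ with
\[
\en{G_\omega f}_{Q_{1/2}(y)\cap\Omega_i}
\geq\tfrac12L^{-n}\varphi_i^\omega(f)>0 .
\]
The cube $Q_{1/2}(y)$ meets $\Omega_i$. By \eqref{contr} it is not
contained in $\Omega_{i+1}$. Move $y$ away from its nearest center by
$30\ell$, along a coordinate that realizes the distance. The centers are
well separated, so the new site $y'$ has $d(y')=d(y)+30\ell$. It is
good; let $k$ be a free site of $y'$. Then $k\in\mathcal C$, and the
first part of \eqref{site} holds. Moreover, with $R=40\ell$,
\[
Q_{1/2}(y)\subset Q_R(k),\qquad Q_{bR}(k)\subset\Omega_{i-h}.
\]
So \eqref{ps2} applies to $G_\omega f$ with $N=a_i+\log(2L^n)$. Since
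$a_i\geq1$, it gives the second part of \eqref{site}.

\medskip\noindent
\emph{Step 5. The effect of one site.}
Let $i$ be quiet for $\omega\in\cR$, let $f$ satisfy \eqref{q2}, and let
$k$ be given by Step 4. Put $j=i+q$. We claim that there is no
$\omega'\in\cR$ such that
\begin{equation}\label{excl}
i\text{ is quiet for }\omega',\qquad
\omega'=\omega\text{ on }S_{j+1}\setminus\{k\},\qquad
\omega'_k\geq\tfrac23 .
\end{equation}

Suppose that there is one. Let $\omega^s$ be obtained from $\omega$ by
giving the value $s$ to the variable at $k$. Let $\hat\omega=\omega^s$
with $s=\omega'_k$. All the $\omega^s$ are admissible, by Lemma
\ref{le:free} with $d=\ell^2$. Hence
\[
\Lambda(g):=T_{\hat\omega}(g)-T_\omega(g)
=\int_{\omega_k}^{\omega'_k}\|\Gamma_kG_{\omega^s}g\|^2\,ds .
\]
By \eqref{resid}, each of $\|\Gamma_kG_{\omega^s}g\|$ and
$\|\Gamma_kG_\omega g\|$ is at most $C\Theta$ times the other. Since
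$\frac13\leq\omega_k'-\omega_k\leq1$, we get
\begin{equation}\label{Lam}
\Theta^{-3}\|\Gamma_kG_\omega g\|^2\leq\Lambda(g)
\leq\Theta^3\|\Gamma_kG_\omega g\|^2\leq F_i^\omega(g).
\end{equation}
The last inequality follows from \eqref{contr} and the first part of
\eqref{site}.

The configurations $\omega$ and $\omega'$ agree on $S_{i+1}$. By
\eqref{comp} and \eqref{contr}, $2F_i^\omega\leq F_{i-1}^{\omega'}$, and
hence $T_{\omega'}-F_{i-1}^{\omega'}\leq T_\omega-F_i^\omega$. Together
with \eqref{q1} for $\omega'$, this gives
\begin{equation}\label{indices}
\ind_j(\omega')=\ind_{i-1}(\omega')\geq\ind_i(\omega).
\end{equation}

Next, $\hat\omega$ and $\omega'$ agree on $S_{j+1}$. So \eqref{comp}
gives $T_{\omega'}-F_j^{\omega'}\geq T_{\hat\omega}-5F_j^{\hat\omega}$.
By \eqref{resid}, the function $v=G_{\hat\omega}g-G_\omega g$ satisfies
$\en v_\T\leq C\Theta\|\Gamma_kG_\omega g\|$, and it is a solution for
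$\hat\omega$ in $\Omega_{i+5}$. Lemma \ref{le:dec}(i) yields
$\en v_{\Omega_j}\leq C\eta\Theta\|\Gamma_kG_\omega g\|$. By
\eqref{Lam}, $5F_j^{\hat\omega}\leq10F_j^\omega+\Lambda/2$. Dropping the
index $\omega$, we have shown that
\[
T_{\omega'}-F_j^{\omega'}\geq T+\tfrac12\Lambda-10F_j .
\]

By \eqref{indices}, the form on the right is negative definite on a
subspace $Z_-$ of dimension $\ind_i(\omega)$. On the other hand,
$T\geq F_i$ on a subspace $Z_+$ of codimension $\ind_i(\omega)$. Since
$F_i\geq10F_j$ and $\Lambda\geq0$, these subspaces meet only at $0$. So
we can write $f=f_-+f_+$ with $f_\pm\in Z_\pm$. By \eqref{null},
\[
T(f_-)=T(f)-2T(f,f_+)+T(f_+)\geq F_i(f_+)-2F_j(f)-F_j(f_+).
\]
We also have
\[
T(f_-)+\tfrac12\Lambda(f_-)\leq10F_j(f_-)\leq20F_j(f)+20F_j(f_+).
\]
Since $21F_j\leq F_i/2$, these inequalities give
$F_i(f_+)+\Lambda(f_-)\leq44F_j(f)$. Using \eqref{Lam}, \eqref{null} and
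\eqref{q2}, we conclude that
\[
\Lambda(f)\leq2\Lambda(f_-)+2F_i(f_+)\leq88F_j(f)
\leq176\,e^{-6\ell^3a_i}\varphi_i(f)^2 .
\]
But \eqref{Lam} and \eqref{site} give
$\Lambda(f)\geq\Theta^{-3}e^{-2\ell^3a_i}\varphi_i(f)^2$. Since
$a_i\geq1$ and $\varphi_i(f)>0$, this is a contradiction.

\medskip\noindent
\emph{Step 6. The probability of $\cR$.}
Let $\cR_i$ be the set of configurations which agree on $S_{i+q+1}$ with
some element of $\cR$ for which $i$ is quiet. This event depends only on
the variables in $S_{i+q+1}$. Fix the variables in $S_{i+1}$, and let
$P$ be the conditional probability of $\cR_i$.

Let $\omega\in\cR_i$, and apply Steps 4 and 5 to an element of $\cR$
that witnesses this. We obtain $k\in\mathcal C\cap S_{i+5}$ such that,
by \eqref{excl}, replacing $\omega_k$ by any value in $[\frac23,1]$
takes $\omega$ out of $\cR_i$. Let $p_+=\PP(\omega_0\geq\frac23)>0$, and
draw the new value independently from the law conditioned on
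$[\frac23,1]$. For a fixed $k\in\mathcal C$, the modified configuration
lies outside $\cR_i$ with probability at most $(1-P)/p_+$. Summing over
$k$ gives $P\leq C\ell^{2n}(1-P)$. Hence $P\leq1-\ell^{-2n-1}$.

Fix a residue class modulo $q$, and let $M$ be the number of its indices
$i$ for which $\omega\notin\cR_i$. The events $\cR_{i-q}$,
$\cR_{i-2q},\dots$ are determined by the variables in $S_{i+1}$.
Successive conditioning therefore gives
\[
\mathbb E\,2^{-M}\leq\big(1-\tfrac12\ell^{-2n-1}\big)^J
\leq e^{-\ell^{2n+3}/2}.
\]
If $\omega\in\cR$, then $\omega\in\cR_i$ for every quiet $i$. By
\eqref{few}, $M\leq2\ell^{2n+2}$ for at least one class. By Markov's
inequality,
\[
\PP(\cR)\leq q\,2^{2\ell^{2n+2}}e^{-\ell^{2n+3}/2}\leq e^{-2\ell}.
\qedhere
\]
\end{proof}

Given a large integer $L_0$, we set $\kappa=L_0^{-1/100}$ and
\begin{gather*}
L_{j+1}=L_j^\alpha,\qquad m_0=2L_0^{-1/10},\qquad
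m_{j+1}=m_j(1-L_{j+1}^{-1/5}),\\
I=[E_--\kappa/4,E_++\kappa/4],\qquad I'=[E_--\kappa/2,E_++\kappa/2].
\end{gather*}
Then $m_j\geq m_0/2\geq L_j^{-1/10}$ for all $j$.

\begin{theo}[Multiscale estimates]\label{th:msa}
If $L_0$ is large enough, the following statements hold with $p=p_0$ for
all $j$. They hold with any given integer $p$ for all large $j$.

{\rm(a)} For every $E\in I'$, a given site fails to be
$(L_j,m_j,E)$--good with probability at most $L_j^{-p}$.

{\rm(b)} Let $y,y'\in\Z^n$, $|y-y'|>20L_j$. The probability that, for
some $E\in I$, neither $y$ nor $y'$ is $(L_j,m_j,E)$--regular is at most
$L_j^{-p}$.
\end{theo}

\begin{proof}
Proposition \ref{pr:init} gives the case $j=0$. Assume (a) and (b) with
exponent $p_0$ at the scale $\ell=L_j$. It suffices to deduce them with
any exponent $p\geq p_0$ at the scale $L=L_{j+1}$, when $\ell$ is large
in terms of $p$ and the data. Let $K=2(p+n)$.

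(a) By independence, the probability that $\T$ contains $K+1$ sites
which are not $(\ell,m_j,E)$--good and are pairwise more than $20\ell$
apart is at most $((20L)^n\ell^{-p_0})^{K+1}\leq L^{-K}$. Otherwise, all
sites outside some defect set $B$ are good. There are at most
$(20L)^{nK}$ defect sets. By Theorem \ref{th:wegner}, with probability
at least $1-2L^{-K}$ such a set $B$ exists and
\begin{equation}\label{nonres}
\dist(E,\spec H_\omega)>3\delta_L .
\end{equation}

On this event choose a site $y$ with $|y|\leq L/2$ and
$\dist(y,B)\geq2L^{3/4}$, and let $k$ be a free site of $y$. Apply Lemma
\ref{le:free} with $t=0$, $\tau=3\delta_L$ and $d=L^{3/4}$. For every
value of the variable at $k$, the spectrum stays at distance at least
$2\delta_L$ from $E$. So Lemma \ref{le:dec}(ii) applies at all energies
within $\delta_L$ of $E$. Hence the origin is $(L,m_{j+1},E)$--good,
with free site $k$.

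(b) Build two independent tori from the variables in $y+[-10L,10L)^n$
and in $y'+[-10L,10L)^n$. Suppose that, for some $E\in I$, one of them
contains $K$ sites which are not $(\ell,m_j,E)$--regular and are
pairwise more than $20\ell$ apart. Grouping these sites in pairs and
using (b) at scale $\ell$, we see that this has probability at most
$2((20L)^{2n}\ell^{-p_0})^{K/2}\leq CL^{-p-n}$.

Suppose instead that this does not happen, and that neither $y$ nor $y'$
is $(L,m_{j+1},E)$--regular for some $E\in I$. By Lemma
\ref{le:dec}(ii), both tori have an eigenvalue within $\delta_L$ of $E$.
So \eqref{nonres} fails for the second torus at one of the at most
$CL^n$ eigenvalues of the first torus in $I'$. By independence, this has
probability at most $CL^{n-K}$. The two bounds add up to less than
$L^{-p}$.
\end{proof}

\begin{theo}[Localization]\label{th:main}
Let $n\geq3$. Let $H_\omega$ be the operator on $\R^n$ defined in
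Section \ref{sec:not}, of type {\rm(E)}, {\rm(M)} or {\rm(A)}, and
assume \eqref{gap}. There exist $\varepsilon,c>0$ such that the
following holds for $I=[E_--\varepsilon,E_++\varepsilon]$.

{\rm(i)} Almost surely, the spectrum of $H_\omega$ in $I$ is pure point,
and every eigenfunction $u$ with eigenvalue in $I$ satisfies
$[u]_y\leq C_ue^{-c|y|}$ for all $y\in\Z^n$.

{\rm(ii)} Let $\chi_y$ be the characteristic function of $Q_{1/2}(y)$.
For every $p$ and all $y,y'\in\Z^n$,
\[
\mathbb E\,\sup_{|\Phi|\leq1}
\big\|\chi_y\,\Phi(H_\omega)\mathbf 1_I(H_\omega)\,\chi_{y'}\big\|
\leq C_p(1+|y-y'|)^{-p},
\]
where the supremum is over Borel functions $\Phi$.
\end{theo}

\begin{proof}
We take the interval $I$ of Theorem \ref{th:msa} and argue as in
\cite{DK}.

(i) We use the generalized eigenfunction expansion for classical wave
operators \cite{KKS}. It states that for almost every $E>0$, with
respect to the spectral measure of $H_\omega$, there is a nonzero weak
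solution of $D^*A_\omega Du=Eu$ on $\R^n$ such that $[u]_y$ grows at
most polynomially. It suffices to prove that, almost surely, every such
solution with $E\in I$ decays exponentially.

By Theorem \ref{th:msa}(b) and the Borel--Cantelli lemma, the following
holds almost surely for every site $y_0$ and all large $j$. If $E\in I$
and $20L_j<|y-y_0|\leq100L_{j+1}$, then $y_0$ or $y$ is
$(L_j,m_j,E)$--regular. Given $u$, choose $y_0$ with $[u]_{y_0}>0$. By
the polynomial bound, $y_0$ is not regular for large $j$, so all those
sites $y$ are regular. If $50L_j\leq|y-y_0|\leq50L_{j+1}$, we can apply
the regularity inequality $\lfloor|y-y_0|/(2L_j)\rfloor$ times, starting
from $y$. Hence $[u]_y\leq e^{-m_0|y-y_0|/8}$ for large $|y|$.

(ii) Let $v$ be in the range of $\mathbf 1_I(H_\omega)$. Then
$\|H_\omega^jv\|\leq C^j\|v\|$ for all $j$, and in case (M) these
functions are divergence free. A finite iteration of the interior
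$W^{2,s}$ estimates and of the Sobolev inequality gives
$\|v\|_\infty\leq C\|v\|$. Let $\{\psi_l\}$ be an orthonormal basis of
this range consisting of eigenfunctions. It follows that
$\sum_l[\psi_l]_z^2\leq C$ for every site $z$.

The supremum in (ii) is at most
$\Sigma=\sum_l[\psi_l]_y[\psi_l]_{y'}\leq C$. Let
$20L_j<|y-y'|\leq20L_{j+1}$. Outside the event in Theorem
\ref{th:msa}(b), one of $y,y'$ is regular at each eigenvalue in $I$. The
Cauchy--Schwarz inequality then gives $\Sigma\leq CL_j^ne^{-m_jL_j}$. So
$\mathbb E\,\Sigma\leq C_pL_j^{-p}\leq C'_p|y-y'|^{-p/\alpha}$, and $p$
is arbitrary.
\end{proof}

\begin{rem}
Let $(E_-,E_+)$ be a maximal interval satisfying \eqref{gap}. The
Floquet eigenvalues are continuous and nondecreasing in $s$. Hence $E_+$
belongs to the spectrum for $\omega\equiv0$, and $E_-$ to the spectrum
for $\omega\equiv1$. Almost surely, $\omega$ is arbitrarily close to
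each of these configurations on arbitrarily large cubes. By Weyl's
criterion, both $E_-$ and $E_+$ belong to $\spec H_\omega$. Thus Theorem
\ref{th:main} gives localized spectrum on both sides of the gap.
\end{rem}

\begin{thebibliography}{AMRV}

\bibitem[AM]{AM} G. Alessandrini, A. Morassi, Strong unique continuation
for the Lam\'e system of elasticity, \emph{Comm. Partial Differential
Equations} 26 (2001), 1787--1810.

\bibitem[AMRV]{AMRV} G. Alessandrini, A. Morassi, E. Rosset,
S. Vessella, On doubling inequalities for elliptic systems, \emph{J.
Math. Anal. Appl.} 357 (2009), 349--355.

\bibitem[An]{An} P. W. Anderson, The question of classical localization:
a theory of white paint?, \emph{Philos. Mag. B} 52 (1985), 505--509.

\bibitem[BK]{BK} J. Bourgain, C. E. Kenig, On localization in the
continuous Anderson--Bernoulli model in higher dimension, \emph{Invent.
Math.} 161 (2005), 389--426.

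\bibitem[DS]{DS} J. Ding, C. K. Smart, Localization near the edge for
the Anderson Bernoulli model on the two dimensional lattice,
\emph{Invent. Math.} 219 (2020), 467--506.

\bibitem[DK]{DK} H. von Dreifus, A. Klein, A new proof of localization
in the Anderson tight binding model, \emph{Comm. Math. Phys.} 124
(1989), 285--299.

\bibitem[EV]{EV} L. Escauriaza, S. Vessella, Optimal three cylinder
inequalities for solutions to parabolic equations with Lipschitz leading
coefficients, \emph{Contemp. Math.} 333 (2003), 79--87.

\bibitem[FK1]{FK1} A. Figotin, A. Klein, Localization of classical waves
I: acoustic waves, \emph{Comm. Math. Phys.} 180 (1996), 439--482.

\bibitem[FK2]{FK2} A. Figotin, A. Klein, Localization of classical waves
II: electromagnetic waves, \emph{Comm. Math. Phys.} 184 (1997),
411--441.

\bibitem[FS]{FS} J. Fr\"ohlich, T. Spencer, Absence of diffusion in the
Anderson tight binding model for large disorder or low energy,
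\emph{Comm. Math. Phys.} 88 (1983), 151--184.

\bibitem[GK]{GK} F. Germinet, A. Klein, A comprehensive proof of
localization for continuous Anderson models with singular random
potentials, \emph{J. Eur. Math. Soc.} 15 (2013), 53--143.

\bibitem[Im]{Im} J. Z. Imbrie, Localization and eigenvalue statistics
for the lattice Anderson model with discrete disorder, \emph{Rev. Math.
Phys.} 33 (2021).

\bibitem[Jo]{Jo} S. John, Strong localization of photons in certain
disordered dielectric superlattices, \emph{Phys. Rev. Lett.} 58 (1987),
2486--2489.

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation Theory for Linear
Operators}, 2nd ed., Springer, Berlin, 1976.

\bibitem[KSS]{KSS} W. Kirsch, P. Stollmann, G. Stolz, Localization for
random perturbations of periodic Schr\"odinger operators, \emph{Random
Oper. Stochastic Equations} 6 (1998), 241--268.

\bibitem[KK]{KK} A. Klein, A. Koines, A general framework for
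localization of classical waves II: random media, \emph{Math. Phys.
Anal. Geom.} 7 (2004), 151--185.

\bibitem[KKS]{KKS} A. Klein, A. Koines, M. Seifert, Generalized
eigenfunctions for waves in inhomogeneous media, \emph{J. Funct. Anal.}
190 (2002), 255--291.

\bibitem[LZ]{LZ} L. Li, L. Zhang, Anderson--Bernoulli localization on
the three--dimensional lattice and discrete unique continuation
principle, \emph{Duke Math. J.} 171 (2022), 327--415.

\bibitem[NRT]{NRT} I. Naki\'c, C. Rose, M. Tautenhahn, A quantitative
Carleman estimate for second order elliptic operators, \emph{Proc. Roy.
Soc. Edinburgh Sect. A} 149 (2019), 915--938; arXiv:1502.07575.

\bibitem[ST]{ST} A. Seelmann, M. T\"aufer, Band edge localization beyond
regular Floquet eigenvalues, \emph{Ann. Henri Poincar\'e} 21 (2020),
2151--2166.

\end{thebibliography}
\end{document}
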